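\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=2.1cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\RE}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}[1]{\frac{1}{#1}}
\newcommand{\alg}{\textrm{SplitMerge}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\polar}{polar}

\begin{document}

\title{Breaking the $d/4$ Barrier for\\ Approximate Bichromatic Closest Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The bichromatic closest pair problem asks for a red--blue pair at minimum distance among $n$ red and blue points in $\RE^d$. We study its approximate version in fixed dimension, where any pair whose distance is within a factor of $1+\eps$ of the minimum may be reported. The dependence on $n$ has long been known to be linear, so the complexity is decided by the dependence on $\eps$. A sequence of results lowered the exponent of $1/\eps$ from $d$ to roughly $d/2$, then $d/3$, and in 2017 to $d/4$. Whether the coefficient $1/4$ can be improved has remained open.

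We show that it can be halved. First, for every constant $\eta > 0$, an approximate bichromatic closest pair can be found in expected time $O\big(n/\eps^{d/8+\eta}\big)$. Second, in time $O\big(n \log n + n/\eps^{d/8+\eta}\big)$ we can approximate the Euclidean minimum spanning tree edge by edge, and hence also the bottleneck spanning tree and the single-linkage clustering. Both results follow from a third, a new trade-off between preprocessing and query time for approximate extreme-point queries. The analysis rests on a tight bound for the number of near-incidences between the points and the supporting hyperplanes of a convex body. We prove this bound by applying the Mahler-volume argument of Arya, da Fonseca, and Mount at both ends of each incidence and combining it with Plancherel's theorem.
\end{abstract}

\section{Introduction} \label{sec:intro}

Measuring how close two point sets come to each other is among the oldest tasks in computational geometry. Let $X$ be a set of $n$ distinct points in $\RE^d$, each colored red or blue, with both colors present. A \emph{bichromatic closest pair} is a red point and a blue point whose Euclidean distance is as small as possible. Finding such a pair is the core step in computing Euclidean minimum spanning trees and single-linkage clusterings. The dimension $d \ge 2$ is a constant everywhere in this paper.

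In the plane the problem can be solved exactly in $O(n \log n)$ time. In higher dimensions, the algorithm of Agarwal, Edelsbrunner, Schwarzkopf, and Welzl~\cite{AESW91} takes time roughly $n^{2 - 2/(\ceil{d/2}+1)}$, which approaches the cost of trying all pairs as $d$ grows. It is therefore natural to allow a small error. For $0 < \eps \le 1/2$, an \emph{$\eps$-approximate bichromatic closest pair} is a red--blue pair whose distance is at most $1+\eps$ times the minimum.

Khuller and Matias~\cite{KhM95} showed how to find such a pair in expected time linear in $n$, at the price of a factor of about $1/\eps^d$. This factor dominates the running time even in moderate dimensions, and much effort has gone into reducing it. The methods of Callahan and Kosaraju~\cite{CaK93} give an exponent of roughly $d/2$. Arya and Chan~\cite{ArC14} lowered it to roughly $d/3$. In 2017, Arya, da Fonseca, and Mount~\cite{AFM17b} obtained expected time $O\big(n/\eps^{d/4+\eta}\big)$ for any constant $\eta > 0$, using Macbeath regions. Chan~\cite{Cha18} independently reached the exponent $d/4 + O(1)$ using Chebyshev polynomials. To our knowledge, the coefficient $1/4$ has not been improved since.

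There is a simple reason why two such different methods stop at the same place. A grid breaks the input into pieces of total size $O(n)$. A piece with $m$ points can be solved in roughly $m + 1/\eps^{d/2}$ time by building an approximate description of a convex body in $\RE^{d+1}$, or in $m^2$ time by brute force. The two costs meet at $m = 1/\eps^{d/4}$. The term $1/\eps^{d/2}$ is the size of Dudley's approximation~\cite{Dud74}, which is optimal in the worst case. Substituting the exact algorithm for brute force lowers the resulting exponent by at most $1/2$. To do substantially better, one has to beat brute force on pieces that are far too small to pay for a description of the convex body.

\medskip

Our main result shows that this is possible.

\begin{theorem} \label{thm:bcp}
Given $n$ red and blue points in $\RE^d$, a parameter $0 < \eps \le 1/2$, and a constant $\eta > 0$, an $\eps$-approximate bichromatic closest pair can be computed in expected time
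\[
	O\left( n/\eps^{\frac{d}{8} + \eta} \right).
\]
The algorithm can be made deterministic at an additive cost of $O(n \log n)$. The implied constants depend on $d$ and $\eta$ alone.
\end{theorem}

At the critical size $n = 1/\eps^{d/4}$, where the earlier algorithms take nearly quadratic time, ours takes time roughly $n^{3/2}$. The exponent is smaller than that of~\cite{AFM17b,Cha18} in every dimension, and it is smaller than that of the hybrid with the exact algorithm for every $d \ge 5$. We do not prove that $d/8$ is optimal.

The improvement carries over to spanning trees.

\begin{theorem} \label{thm:mst}
Given a set $X$ of $n$ points in $\RE^d$, a parameter $0 < \eps \le 1/2$, and a constant $\eta > 0$, in time
\[
	O\left( n \log n + n/\eps^{\frac{d}{8} + \eta} \right)
\]
one can compute a spanning tree of $X$ in which any two points $p$ and $q$ are joined by a path whose edges all have length at most $(1+\eps) \|p-q\|$. Consequently, for every $i$, its $i$th shortest edge is at most $1+\eps$ times as long as the $i$th shortest edge of a Euclidean minimum spanning tree.
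\end{theorem}

Such a tree approximates the minimum total weight, the minimum bottleneck, and every level of the single-linkage clustering. The best earlier bound that we know for the bottleneck is $O\big((n \log n)/\eps^{d/4+\eta}\big)$ expected time~\cite{AFM17b}. If only the total weight matters, errors can be averaged over the edges. Arya and Mount~\cite{ArM16} exploited this to obtain an exponent of roughly $2$ in every dimension, and for that weaker objective our exponent is smaller than theirs only when $d \le 15$.

\medskip

Both theorems come from a single data structure. For a compact set $Y \subset \RE^d$ and a vector $u$, let $h_Y(u) = \max_{y \in Y} \ang{y,u}$ and $\wid_Y(u) = h_Y(u) + h_Y(-u)$. Given $u$, an \emph{$\eps$-approximate extreme-point query} on a finite set $X$ returns a point $x \in X$ such that
\[
	\ang{x,u} ~\ge~ h_X(u) - \eps \cdot \wid_X(u).
\]

\begin{theorem} \label{thm:trade-off}
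Given a set $X$ of $n$ points in $\RE^d$, a parameter $0 < \eps \le 1/2$, and constants $0 \le \theta \le 1$ and $\eta > 0$, one can deterministically build a structure for $\eps$-approximate extreme-point queries with
\[
	\text{Preprocessing and space:~} O\left( n/\eps^{\theta^2 \frac{d-1}{2} + \eta} \right)
	\qquad
	\text{Query time:~} O\left( 1/\eps^{(1-\theta)^2 \frac{d-1}{2} + \eta} \right).
\]
\end{theorem}

The choice described above, between a full approximation and brute force, yields the coefficients $\theta$ and $1-\theta$. Theorem~\ref{thm:trade-off} replaces both by their squares. The exponent $d/8$ results from taking $\theta = 1/2$ in dimension $d+1$. Further consequences, for the diameter, the Hausdorff distance, and nearest neighbor searching, are given in Theorem~\ref{thm:more}.

\medskip

The data structure is a tree in which each level sharpens the answer by a large constant factor $\Theta(1/\delta)$. At a node, the points are divided into groups, and each query direction is sent to a list of groups that are nearly extreme for it. There are two ways to continue. We can make each group a child, and then the query must be copied to every group on its list. Alternatively, we can merge the groups of each list into one child, and then a point must be copied to every list that contains its group. Either option can be expensive. We will see that, once the groups are sorted into a few classes, the \emph{product} of the two costs is $O\big(1/\delta^{(d-1)/2}\big)$. Alternating between the options gives the trade-off.

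The bound on the product comes from a geometric fact that we call the \emph{incidence bound} (Lemma~\ref{lem:incidence}). It implies that the total length of the lists, and not merely their number, is within a constant factor of Dudley's bound. The starting point of the proof is the area-product bound that Arya, da Fonseca, and Mount~\cite[Lemma~5.2]{AFM18} introduced for approximate polytope membership. They observed that a small patch of a convex surface and its set of normal directions are approximately polar to each other. By the lower bound on the Mahler volume, the two cannot both be small. This principle was later used to count caps and Macbeath regions~\cite{AAFM22,AFM23}. We need to count pairs of such objects, so we invoke it twice, once for the point and once for the hyperplane. This assigns to each incidence a set of volume $\Omega(\delta^{2d})$ in a space of paths of length three. These sets are disjoint, and a short Fourier argument bounds the volume of the whole space.

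Section~\ref{sec:prelim} collects the tools we need. In Section~\ref{sec:incidence} we state the incidence bound and use it to build the groups and lists. The data structure is described in Section~\ref{sec:structure} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:apps} contains the reductions that give Theorems~\ref{thm:bcp} and~\ref{thm:mst}. The incidence bound is proved in Section~\ref{sec:proof}.

\section{Preliminaries} \label{sec:prelim}

We write $B$ for the closed unit ball centered at the origin, $K \oplus \delta$ for the set of points within distance $\delta$ of $K$, and $\lg$ for the logarithm to base $2$. A \emph{convex body} is a compact convex set with nonempty interior. Our algorithms run on a real RAM. In Section~\ref{sec:apps} we also allow the operations that are customary for grids and compressed quadtrees, namely floors, integer logarithms, bitwise operations, and (for the randomized bound) hashing~\cite{HP11}.

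\subsection{Preconditioning}

The definition of an extreme-point query is invariant under affine maps, so we may fatten a point set before working with it. The following lemma is standard~\cite{BHP01,AHV04}. We include the proof because our sets need not be full-dimensional.

\begin{lemma} \label{lem:fat}
There is a constant $\gamma > 0$, depending only on $d$, with the following property. Given a nonempty finite set $Y \subset \RE^d$, in $O(|Y|)$ time one can compute an affine bijection $\Phi$ from the affine hull of $Y$ onto a linear subspace $V \subseteq \RE^d$, such that $\Phi(Y) \subseteq B$ and $\wid_{\Phi(Y)}(u) \ge \gamma$ for every unit vector $u \in V$.
\end{lemma}

\begin{proof}
Let $m$ be the dimension of the affine hull, and pick $y_0 \in Y$. For $i = 1, \ldots, m$, let $y_i$ be a point of $Y$ farthest from the affine hull of $y_0, \ldots, y_{i-1}$, and let $r_i$ be its distance from this hull. Let $e_1, \ldots, e_m$ be the Gram--Schmidt orthonormalization of the vectors $y_i - y_0$. Take $V = \RE^m \times \{0\}$, and let the $i$th coordinate of $\Phi(y)$ be $\ang{y - y_0, e_i}/(r_i \sqrt{d})$.

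By the choice of $y_i$, every coordinate of every point of $\Phi(Y)$ has absolute value at most $1/\sqrt{d}$, so $\Phi(Y) \subseteq B$. The vectors $\Phi(y_1), \ldots, \Phi(y_m)$ form a triangular matrix with bounded entries and with $1/\sqrt{d}$ on the diagonal. The norm of its inverse is therefore bounded in terms of $d$. Since $\Phi(y_0) = 0$, the bound on the width follows.
\end{proof}

\subsection{Polar Bodies and the Mahler Volume}

For a convex body $G$ with the origin in its interior, let
\[
	\polar(G) ~=~ \{ y : \ang{y,z} \le 1 \text{ for all } z \in G \}.
\]
The \emph{Mahler volume} of $G$ is $\vol(G) \cdot \vol(\polar(G))$. We will apply polarity to the difference body $G - G = \{z - z' : z, z' \in G\}$, which is symmetric about the origin wherever $G$ lies.

\begin{lemma} \label{lem:mahler}
There is a constant $c_m > 0$, depending only on $d$, such that every convex body $G$ in $\RE^d$ satisfies $\vol(G) \cdot \vol(\polar(G-G)) \ge c_m$.
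\end{lemma}

\begin{proof}
Mahler~\cite{Mah39} proved that every origin-symmetric convex body has Mahler volume at least $4^d/(d!)^2$. Rogers and Shephard~\cite{RoS57} proved that $\vol(G-G) \le \binom{2d}{d} \vol(G)$. Apply the first inequality to $G-G$ and then use the second.
\end{proof}

\section{Incidences and Cap Covers} \label{sec:incidence}

Let $K \subseteq B$ be a nonempty compact convex set, let $0 < \delta \le 1$, and let $K^+ = K \oplus \delta$. For a point $z$ and a vector $v$ in $\RE^d$, define the \emph{slack}
\[
	w(z,v) ~=~ h_{K^+}(v) - \ang{z,v} ~=~ h_K(v) + \delta \|v\| - \ang{z,v}.
\]
When $v$ is a unit vector, this is the signed distance from $z$ to the supporting hyperplane of $K^+$ with outer normal $v$. The slack is affine in $z$, and it is convex and positively homogeneous in $v$. A point $z$ lies in $K^+$ if and only if $w(z,v) \ge 0$ for all $v$. For $x \in K$ we have $w(x,v) \ge \delta \|v\|$.

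We wish to regard two points, or two directions, as interchangeable when their slacks are always comparable. Call a set $X_0 \subseteq K$ \emph{separated} if, for any two distinct $x, x' \in X_0$, there is a unit vector $u$ such that $w(x,u)$ and $w(x',u)$ differ by a factor greater than $3$. Likewise, call a set $U_0$ of unit vectors \emph{separated} if, for any two distinct $u, u' \in U_0$, there is a point $x \in K$ such that $w(x,u)$ and $w(x,u')$ differ by a factor greater than $3$. A point $x \in K$ and a unit vector $u$ are \emph{incident} if $w(x,u) \le 36 \delta$.

\begin{lemma}[Incidence Bound] \label{lem:incidence}
There is a constant $c_1 \ge 1$, depending only on $d$, such that for all $K$ and $\delta$ as above and all separated sets $X_0$ and $U_0$, at most $c_1/\delta^{(d-1)/2}$ pairs of $X_0 \times U_0$ are incident.
\end{lemma}

We postpone the proof to Section~\ref{sec:proof}. The bound is tight. If $K = B$, then $w(x,u) = \delta + \|x-u\|^2/2$ for unit vectors $x$ and $u$, so we may take $X_0 = U_0$ to be a maximal set of unit vectors at pairwise distances greater than $2\sqrt{\delta}$. In this example each point has $O(1)$ incidences. In general the degrees are unbounded. The apex of a circular cone is incident to many directions, and the normal of its base is incident to many points. The lemma limits how often this can happen.

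We now turn the incidence bound into one step of a search.

\begin{lemma} \label{lem:cover}
There is a constant $c_2$, depending only on $d$, with the following property. Fix $0 < \delta \le 1$. Given a nonempty finite set $Y \subset \RE^d$, in $O(|Y|)$ time one can partition $Y$ into \emph{groups} and compute a collection of \emph{lists} of groups, of total length at most $c_1/\delta^{(d-1)/2}$. Given any vector $u$, in $O(1)$ time one can then select a list such that
\begin{enumerate}
\item[$(i)$] some group on the list contains a point $y$ with $\ang{y,u} = h_Y(u)$, and
\item[$(ii)$] every point $y$ of every group on the list satisfies $\ang{y,u} \ge h_Y(u) - c_2 \delta \cdot \wid_Y(u)$.
\end{enumerate}
The selection requires $O(1)$ stored words. The constants hidden in the time and space bounds depend on $d$ and $\delta$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:fat} and replace $Y$ by $\Phi(Y)$. The function $\ang{\cdot,u}$ becomes an affine function on $V$, and we replace $u$ by its gradient in $V$. Conditions (i) and (ii) are not affected by this change or by positive scaling of $u$. If the gradient is zero, then any nonempty list will do, and we use the list selected for an arbitrary unit vector. It therefore suffices to treat unit vectors $u$ and a set $Y \subseteq B$, and to prove (i) together with
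\begin{equation} \label{eq:absolute}
	h_Y(u) - \ang{y,u} ~\le~ 327 \delta
\end{equation}
in place of (ii). We may then take $c_2 = 327/\gamma$.

Overlay a grid whose cells have diameter $\delta$, and form $\widetilde{Y}$ by keeping one point of $Y$ from each nonempty cell. Let $\widetilde{U}$ be a fixed finite set of unit vectors such that every unit vector is within distance $\delta$ of one of them. Let $K = \conv(\widetilde{Y})$, and consider the matrix of slacks with rows indexed by $\widetilde{Y}$ and columns indexed by $\widetilde{U}$. It has constant size and positive entries. Call two rows, or two columns, \emph{similar} if all their corresponding entries are within a factor of $3$. Greedily choose a maximal set $X_0$ of pairwise dissimilar rows and a maximal set $U_0$ of pairwise dissimilar columns of this matrix. Both sets are separated.

For $y \in Y$, let $\tilde{y}$ be the point kept from its grid cell, and let $y_0 \in X_0$ be a fixed row similar to $\tilde{y}$. The points having the same $y_0$ form a group. For each $u_0 \in U_0$, create a list of the groups whose point $y_0$ is incident to $u_0$. Lemma~\ref{lem:incidence} bounds the total length of the lists. Given a unit vector $u$, find $\tilde{u} \in \widetilde{U}$ within distance $\delta$ of $u$, find a column $u_0 \in U_0$ similar to $\tilde{u}$, and select the list of $u_0$. The time and space bounds are immediate.

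Let $g(y,u) = h_Y(u) - \ang{y,u}$. Because $Y$ has diameter at most $2$, we have $|g(y,u) - g(y,\tilde{u})| \le 2\delta$. We also have $|g(y,\tilde{u}) - g(\tilde{y},\tilde{u})| \le \delta$ and $0 \le h_Y(\tilde{u}) - h_K(\tilde{u}) \le \delta$. Together these give
\[
	w(\tilde{y},\tilde{u}) - 4\delta ~\le~ g(y,u) ~\le~ w(\tilde{y},\tilde{u}) + 3\delta.
\]
By similarity, $w(\tilde{y},\tilde{u})$ and $w(y_0,u_0)$ are within a factor of $9$. If $g(y,u) = 0$, then $w(y_0,u_0) \le 36\delta$, so the group of $y$ is on the list. This proves (i). Conversely, if the group of $y$ is on the list, then $w(\tilde{y},\tilde{u}) \le 324\delta$, which proves Eq.~\eqref{eq:absolute}.
\end{proof}

\section{The Data Structure and Construction} \label{sec:structure}

Let $\delta$ be a small constant, to be chosen in Section~\ref{sec:analysis}, such that $\beta = c_2 \delta \le 1/2$. Define
\[
	H ~=~ \ceil{\lg \frac{c_1}{\delta^{(d-1)/2}}}
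	\qquad\text{and}\qquad
	L ~=~ \ceil{\frac{\lg (1/\eps)}{\lg (1/\beta)}}.
\]
Thus the lists of Lemma~\ref{lem:cover} have total length at most $2^H$, and $\beta^L \le \eps$.

The \emph{degree} of a group is the number of lists that contain it. Groups of degree zero will be discarded. For $0 \le k \le H$, a group belongs to \emph{class $k$} if its degree lies in $[2^k, 2^{k+1})$. The bound on the total length has the following consequence, which is all that the analysis will use:
\begin{equation} \label{eq:class}
	\text{class $k$ has at most $2^{H-k}$ groups, and each lies on fewer than $2^{k+1}$ lists.}
\end{equation}

Each class is handled either by \emph{merging} or by \emph{splitting}. Merging is the cheaper option when $k$ is small, and splitting is cheaper when $k$ is large. Along any path of the tree, class $k$ will be merged in a fraction $p_k$ of its appearances, where
\[
	p_0 ~=~ 1
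	\qquad\text{and}\qquad
	p_k ~=~ \min\left(1, \frac{\theta^2 H}{k}\right) \quad \text{for $1 \le k \le H$}.
\]

Every node has a nonempty point set $Y$ and a \emph{signature} $\sigma$, which is the sequence of classes on the path from the root to the node. The length of $\sigma$ is the node's \emph{level}. The tree is generated by the following procedure, starting with $X$ and the empty signature.

\bigskip
\noindent{\alg}$(Y,\sigma)$:
\begin{enumerate}
\item[(1)] If $\sigma$ has length $L$, create a leaf that stores an arbitrary point of $Y$, and return.

\item[(2)] Apply Lemma~\ref{lem:cover} to $Y$, and sort the groups into classes.

\item[(3)] For each class $k$, let $j$ be the number of times that $k$ occurs in $\sigma$, and let $\sigma k$ denote $\sigma$ with $k$ appended.
\begin{enumerate}
\item[(a)] \emph{Merge.} If $\floor{(j+1) p_k} > \floor{j p_k}$, then for each list that has a group of class $k$, let $Y'$ be the union of its groups of class $k$, and create the child $\alg(Y', \sigma k)$.

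\item[(b)] \emph{Split.} Otherwise, for each group $Y'$ of class $k$, create the child $\alg(Y', \sigma k)$.
\end{enumerate}
\end{enumerate}

A query $u$ begins at the root. At an internal node it selects a list as in Lemma~\ref{lem:cover}. For each merged class, it visits the child created for this list, if there is one. For each split class, it visits the children whose groups are on this list. Among the points stored in the leaves that it reaches, it returns one that maximizes $\ang{\cdot,u}$.

\begin{lemma} \label{lem:correct}
The returned point $x$ satisfies $\ang{x,u} \ge h_X(u) - \eps \cdot \wid_X(u)$.
\end{lemma}

\begin{proof}
Consider a visited internal node with point set $Y$. The point sets of its visited children together make up exactly the groups on the selected list. By Lemma~\ref{lem:cover}(i), one of these sets $Y'$ has $h_{Y'}(u) = h_Y(u)$. By Lemma~\ref{lem:cover}(ii), it also has $\wid_{Y'}(u) \le \beta \cdot \wid_Y(u)$. By induction, the query reaches a leaf whose point set $Y$ satisfies $h_Y(u) = h_X(u)$ and $\wid_Y(u) \le \beta^L \wid_X(u) \le \eps \cdot \wid_X(u)$. Every point of this set meets the required bound, including the stored one.
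\end{proof}

\section{Upper Bound} \label{sec:analysis}

In this section we prove Theorem~\ref{thm:trade-off}. We need to bound the number of nodes that contain a given point and the number that a given query visits. The fractions $p_k$ were chosen to control both numbers, whatever classes occur. (Mixing unbalanced decompositions to obtain a balanced one is a known device in the construction of small circuits for Kronecker powers~\cite{AGP23}. Trade-off curves of a similar shape arise for a different reason in high-dimensional similarity search~\cite{ALRW17}.)

\begin{lemma} \label{lem:balance}
For $0 \le k \le H$, we have $k \, p_k \le \theta^2 H$ and $(H-k)(1-p_k) \le (1-\theta)^2 H$.
\end{lemma}

\begin{proof}
The first inequality holds by definition, and the second is trivial when $p_k = 1$. Otherwise $x = k/H$ is positive and $p_k = \theta^2/x$. By the inequality of arithmetic and geometric means,
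\[
	(1-x)\left(1 - \frac{\theta^2}{x}\right)
		~=~ 1 + \theta^2 - \left(x + \frac{\theta^2}{x}\right)
		~\le~ 1 + \theta^2 - 2\theta
		~=~ (1-\theta)^2. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:count}
For $0 \le \ell \le L$:
\begin{enumerate}
\item[$(i)$] each point of $X$ belongs to at most $\big( (2H+2) \, 2^{\theta^2 H} \big)^{\ell}$ nodes of level $\ell$, and
\item[$(ii)$] each query visits at most $2^{H(H+1)} \big( (H+1) \, 2^{(1-\theta)^2 H} \big)^{\ell}$ nodes of level $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $(H+1)^{\ell}$ signatures of length $\ell$. Fix one of them, and let $n_k$ be the number of times that $k$ occurs in it, so that $\sum_k n_k = \ell$. The signature alone determines which of its $\ell$ steps are merges. Since $p_k \le 1$, the test in Step~(3a) makes exactly $\floor{n_k p_k}$ of the steps of class $k$ merges. The number of splits of class $k$ is therefore at most $n_k (1 - p_k) + 1$.

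Follow a point down the tree through the nodes whose signatures are prefixes of the fixed one. At a split it enters at most one child. At a merge of class $k$ it enters fewer than $2^{k+1}$ children, by~\eqref{eq:class}. By Lemma~\ref{lem:balance}, the number of nodes with the fixed signature that contain the point is at most
\[
	\prod_{k=0}^{H} 2^{(k+1) n_k p_k} ~\le~ 2^{\ell} \cdot 2^{\theta^2 H \ell}.
\]

Now follow a query in the same way. At a merge it enters at most one child. At a split of class $k$ it enters at most $2^{H-k}$ children, again by~\eqref{eq:class}. The number of visited nodes with the fixed signature is thus at most
\[
	\prod_{k=0}^{H} 2^{(H-k)(n_k (1-p_k) + 1)} ~\le~ 2^{H(H+1)} \cdot 2^{(1-\theta)^2 H \ell}.
\]
Summing over the signatures proves both claims.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:trade-off}. Since $c_1$ and $c_2$ do not depend on $\delta$, as $\delta \to 0$ we have
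\[
	\frac{H}{\lg(1/\beta)} ~\to~ \frac{d-1}{2}
	\qquad\text{and}\qquad
	\frac{\lg(2H+2)}{\lg(1/\beta)} ~\to~ 0.
\]
Hence we can fix $\delta$, depending only on $d$ and $\eta$, so that
\[
	(2H+2) \, 2^{\lambda H} ~\le~ (1/\beta)^{\lambda \frac{d-1}{2} + \eta}
	\qquad \text{for all $0 \le \lambda \le 1$}.
\]
With this choice $H$ and $\beta$ are constants, and $(1/\beta)^L \le 1/(\beta \eps) = O(1/\eps)$.

A node with point set $Y$ has $O(1)$ children. Apart from the recursive calls, it is built in $O(|Y|)$ time, and a query spends $O(1)$ time there. The bounds of Lemma~\ref{lem:count} grow geometrically with $\ell$, so their sums are dominated by the term $\ell = L$. Taking $\lambda = \theta^2$ in part~(i) bounds the preprocessing time and the space. Taking $\lambda = (1-\theta)^2$ in part~(ii) bounds the query time. Together with Lemma~\ref{lem:correct}, this establishes Theorem~\ref{thm:trade-off}.

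\section{Closest Pairs and Spanning Trees} \label{sec:apps}

The reductions in this section follow familiar lines~\cite{CaK93,ArC14,AFM17b}. We give the details in order to verify that they cost no further powers of $1/\eps$. The first is the lifting transformation.

\begin{lemma} \label{lem:lift}
Let $0 < \eps \le 1/2$, and let $0 \le \theta \le 1$ and $\eta > 0$ be constants. A set $P$ of $m$ points in $\RE^d$ can be preprocessed in $O\big(m/\eps^{\theta^2 d/2 + \eta}\big)$ time so that the following query takes $O\big(1/\eps^{(1-\theta)^2 d/2 + \eta}\big)$ time. Given $q \in \RE^d$, whose smallest and largest distances to the points of $P$ are $a$ and $b$, return points $p, p' \in P$ with
\[
	\|p - q\|^2 ~\le~ a^2 + \eps b^2
	\qquad\text{and}\qquad
	\|p' - q\|^2 ~\ge~ (1-\eps) b^2.
\]
\end{lemma}

\begin{proof}
Map each $p \in P$ to $p^{\uparrow} = (p, \|p\|^2)$, and apply Theorem~\ref{thm:trade-off} in $\RE^{d+1}$. For $u = (2q,-1)$ we have $\ang{p^{\uparrow},u} = \|q\|^2 - \|p-q\|^2$. The width of the lifted set with respect to $u$ is thus $b^2 - a^2 \le b^2$. The queries $u$ and $-u$ return $p$ and $p'$, respectively.
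\end{proof}

Taking $\theta = 1/2$ and querying with every point of a second set gives the following.

\begin{lemma} \label{lem:pair}
Let $P$ and $P'$ be nonempty finite sets in $\RE^d$, and let $a$ and $b$ be the smallest and largest distances between a point of $P$ and a point of $P'$. In $O\big((|P| + |P'|)/\eps^{d/8+\eta}\big)$ time one can find $p \in P$ and $q \in P'$ with $\|p-q\|^2 \le a^2 + \eps b^2$.
\end{lemma}

\subsection{Spanning Trees}

We prove Theorem~\ref{thm:mst} first. Scale $X$ so that it lies in $[0,1)^d$. By a \emph{cell} we mean a half-open dyadic subcube of $[0,1)^d$ that contains a point of $X$. Two cells of the same diameter $\Delta$ are \emph{near} if the distance between them is at most $\Delta$. They \emph{interact} if they are not near but their parents are. If $p$ and $q$ lie in two interacting cells of diameter $\Delta$, then
\begin{equation} \label{eq:interact}
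	\Delta ~<~ \|p-q\| ~\le~ 6 \Delta.
\end{equation}
Each cell interacts with $O(1)$ others. Any two distinct points of $X$ lie in a pair of interacting cells, namely at the first level at which their cells are not near.

We use two standard structures, each of which can be built in $O(n \log n)$ time. The first is the compressed quadtree of $X$. It lets us decide in $O(\log n)$ time whether a dyadic cube is a cell and, if so, find the subtree that holds its points~\cite[Chapter~2]{HP11}. We store at each node one point of its subtree. The second is a well-separated pair decomposition~\cite{CaK95}. This is a collection of $O(n)$ pairs of subsets of $X$, each subset given with a representative point. Any two distinct points lie on opposite sides of some pair, and the diameter of either side of a pair is at most the distance between the sides.

\begin{lemma} \label{lem:interact}
There are $O(n)$ interacting pairs of cells, and they can be listed in $O(n \log n)$ time. For an integer $s \ge 1$ and a cell $Q$, let $R_Q$ consist of one point of $X$ from each cell that lies $s$ levels below $Q$. The sets $R_Q$, over all cells $Q$ that interact with another cell, have total size $O(s n)$ and can be computed in $O(s n)$ further time.
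\end{lemma}

\begin{proof}
Take points $p, q \in X$ in two interacting cells of diameter $\Delta$. Let $a$ and $b$ be the representatives of a well-separated pair that has $p$ and $q$ on opposite sides, with $a$ on the side of $p$. Then $\|a-b\|$ is within a factor of $3$ of $\|p-q\|$, and $\|a-p\| \le \|p-q\|$. By Eq.~\eqref{eq:interact}, $\Delta = \Theta(\|a-b\|)$, and both cells are within distance $O(\Delta)$ of $a$. So every interacting pair is among $O(1)$ candidates determined by some $(a,b)$. We test the $O(n)$ candidates in the compressed quadtree and remove duplicates by sorting.

Call a cell \emph{branching} if at least two of its children are cells. There are at most $n-1$ branching cells. The size of $R_Q$ is at most $1$ plus $2^d$ times the number of branching cells inside $Q$ that lie fewer than $s$ levels below it. Each branching cell is counted for at most $s$ cells $Q$, so the total size is $O(s n)$. To compute $R_Q$, descend the subtree of $Q$. Stop at any node that is a leaf or lies at least $s$ levels below $Q$, and report its stored point. This takes $O(|R_Q|)$ time.
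\end{proof}

Let $s = \ceil{\lg(8/\eps)}$. For each interacting pair $(Q,Q')$, apply Lemma~\ref{lem:pair} to $R_Q$ and $R_{Q'}$ with parameters $\eps/72$ and $\eta/2$, and add the resulting pair as an edge to a graph $G$ on $X$. Output a minimum spanning tree of $G$. The graph has $O(n)$ edges, and the factor $s$ is absorbed by the remaining $\eta/2$ in the exponent. The total time is therefore $O\big(n \log n + n/\eps^{d/8+\eta}\big)$.

To verify correctness, consider an interacting pair $(Q,Q')$ of diameter $\Delta$, and let $\rho > \Delta$ be the distance between $X \cap Q$ and $X \cap Q'$. Each point of these sets is within distance $\eps\Delta/8$ of a point of $R_Q$ or $R_{Q'}$, respectively. So the distance $\rho'$ between $R_Q$ and $R_{Q'}$ satisfies $\rho \le \rho' \le (1 + \eps/4)\rho$. By Eq.~\eqref{eq:interact}, the edge added for this pair has length at most
\[
	\sqrt{(\rho')^2 + \eps \Delta^2/2} ~\le~ \left(1 + \frac{\eps}{4}\right) \rho' ~\le~ (1+\eps) \rho.
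\]

We claim that any $p, q \in X$ are joined in $G$ by a path whose edges have length at most $(1+\eps)\|p-q\|$. We use induction on $\|p-q\|$, the case $p = q$ being trivial. Let $Q \ni p$ and $Q' \ni q$ be interacting cells, and let $a b$ be their edge, where $a \in Q$ and $b \in Q'$. This edge has length at most $(1+\eps)\|p-q\|$. By Eq.~\eqref{eq:interact}, both $\|p-a\|$ and $\|b-q\|$ are smaller than $\|p-q\|$, so the induction hypothesis supplies the rest of the path.

Paths in a minimum spanning tree of $G$ minimize the longest edge, so the claim holds for the output tree as well. Finally, suppose that the $i$th shortest edge of a Euclidean minimum spanning tree has length $r$. The pairs at distance at most $r$ then form a graph with at most $n-i$ components. By the claim, so do the edges of our tree that have length at most $(1+\eps) r$, and hence there are at least $i$ such edges. This proves Theorem~\ref{thm:mst}.

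\subsection{Bichromatic Closest Pairs}

Let $\rho$ be the smallest red--blue distance. We begin by computing a value $r$ with $\rho \le r \le c \rho$, for a constant $c$ depending only on $d$. The algorithm of Khuller and Matias~\cite{KhM95} does this in $O(n)$ expected time. For a deterministic alternative, apply Theorem~\ref{thm:mst} with $\eps = 1/2$, and let $r$ be the length of the shortest red--blue edge of the tree. The path that joins a closest pair contains a red--blue edge, so $r \le 3\rho/2$.

Distribute the points among the cubes of a grid of side length $r$, either by hashing in $O(n)$ expected time or by sorting in $O(n \log n)$ time. For each cube that contains red points, apply Lemma~\ref{lem:pair} to these points and to the blue points (if any) in the $3^d$ cubes that touch or equal it, using the parameter $\eps' = \eps/(4 d c^2)$. Report the best pair found.

Each point takes part in at most $3^d$ calls, so the calls take $O\big(n/\eps^{d/8+\eta}\big)$ time in all. One of them contains a closest pair, and all red--blue distances in that call are at most $2 r \sqrt{d}$. The reported pair therefore has squared distance at most $\rho^2 + 4 d \eps' r^2 \le (1+\eps)\rho^2$. This proves Theorem~\ref{thm:bcp}.

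\subsection{Further Consequences}

\begin{theorem} \label{thm:more}
Let $0 < \eps \le 1/2$, and let $0 \le \theta \le 1$ and $\eta > 0$ be constants. For sets of $n$ points in $\RE^d$:
\begin{enumerate}
\item[$(i)$] The diameter can be approximated within a factor of $1+\eps$ in $O\big(n/\eps^{d/8+\eta}\big)$ time.
\item[$(ii)$] After $O\big(n \log n \log\inv{\eps} + n/\eps^{\theta^2 d/2+\eta}\big)$ preprocessing time, $\eps$-approximate nearest neighbor queries can be answered in $O\big(\log n + 1/\eps^{(1-\theta)^2 d/2+\eta}\big)$ time.
\item[$(iii)$] The Hausdorff distance between two such sets can be approximated within a factor of $1+\eps$ in $O\big(n \log n \log\inv{\eps} + n/\eps^{d/8+\eta}\big)$ time.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), apply Lemma~\ref{lem:lift} with $\theta = 1/2$, query with each input point $q$, and report the largest distance $\|p'-q\|$. Note that $\sqrt{1-\eps} \ge 1/(1+\eps)$.

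For (ii) we use the approximate Voronoi diagram of Arya, Malamatos, and Mount~\cite{AMM09}, in the form given in~\cite[Lemma~9.1]{AFM18}. In $O(n \log n \log\inv{\eps})$ time it subdivides space into regions and assigns to each region a set of input points, with total size $O(n \log\inv{\eps})$. The region containing a query point $q$ can be found in $O(\log n + \log\log\inv{\eps})$ time, and its set contains an $\eps$-approximate nearest neighbor of $q$. Apart from at most one designated point, the points of this set have distances from $q$ that are within a constant factor of each other. We check the designated point directly and store the others as in Lemma~\ref{lem:lift}. Since $b = O(a)$, the relative error is $O(\eps)$, and it remains to scale $\eps$ by a constant.

Part (iii) follows from (ii) with $\theta = 1/2$, by querying each set with the points of the other.
\end{proof}

For comparison, in the nearest neighbor trade-off of~\cite{AFM17a,AFM17b} the two exponents add up to roughly $d/2$. In part~(ii) their sum is smaller for every $0 < \theta < 1$ (and small enough $\eta$), and it is roughly $d/4$ at $\theta = 1/2$. Part~(i) complements the $O\big(n \log\inv{\eps} + 1/\eps^{(d-1)/2+\eta}\big)$ bound of~\cite{AFM17b}, which remains the better one when $n$ is large.

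\section{Proof of the Incidence Bound} \label{sec:proof}

It remains to prove Lemma~\ref{lem:incidence}. We keep the notation $K$, $\delta$, $K^+$, and $w$ of Section~\ref{sec:incidence}. All constants in this section depend only on $d$.

\subsection{Caps, Dual Caps, and Their Patches}

For a unit vector $u$ and a point $x \in K$, define the \emph{cap} and the \emph{dual cap}
\[
	C(u) ~=~ \{ z \in K^+ : w(z,u) \le \delta \}
	\qquad\text{and}\qquad
	D(x) ~=~ \{ v \in \RE^d : w(x,v) \le \delta \}.
\]
The cap $C(u)$ is a convex body, since it contains half of a ball of radius $\delta$. The dual cap equals $\delta \cdot \polar(K^+ - x)$, so it is a convex body that contains the origin. It lies in $B$ because $w(x,v) \ge \delta\|v\|$. It records the directions for which $x$ is nearly extreme, and it plays the role that the Voronoi patch plays in~\cite{AFM18}. Polarity turns these bodies into neighborhoods of $x$ and $u$, which we call their \emph{patches}:
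\[
	M(x) ~=~ x + \frac{\delta}{2} \polar\big(D(x) - D(x)\big)
	\qquad\text{and}\qquad
	M^*(u) ~=~ u + \frac{\delta}{4} \polar\big(C(u) - C(u)\big).
\]
Up to constant factors, $M(x)$ is the Macbeath region~\cite{Mac52} of $K^+$ at $x$. Lemma~\ref{lem:mahler} gives at once the following solid version of the area-product bound.

\begin{lemma} \label{lem:product}
For every $x \in K$ and every unit vector $u$,
\[
	\vol(M(x)) \cdot \vol(D(x)) ~\ge~ c_m (\delta/2)^d
	\qquad\text{and}\qquad
	\vol(C(u)) \cdot \vol(M^*(u)) ~\ge~ c_m (\delta/4)^d.
\]
\end{lemma}

Next we show that slacks change little within a patch.

\begin{lemma} \label{lem:stable}
Let $x \in K$, and let $u$ be a unit vector.
\begin{enumerate}
\item[$(i)$] If $z \in M(x)$, then $\inv{2} w(x,v) \le w(z,v) \le \frac{3}{2} w(x,v)$ for all $v \in \RE^d$. In particular, $z \in K^+$.
\item[$(ii)$] If $v \in M^*(u)$, then $w(z,v) \le \frac{3}{2} \max(\delta, w(z,u))$ for all $z \in K^+$.
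\item[$(iii)$] If $v \in M^*(u)$, then $\inv{2} w(x,u) \le w(x,v) \le \frac{3}{2} w(x,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we may assume that $v \ne 0$. By homogeneity, the vector $\delta v/w(x,v)$ lies in $D(x)$. Since $0 \in D(x)$, this vector and its negative both lie in $D(x) - D(x)$. The definition of $M(x)$ then gives $|\ang{z-x,v}| \le w(x,v)/2$, which is the claim.

For (ii), write $v = u + y$, and choose $z_0 \in K^+$ with $w(z_0,u) = 0$. Given $z \in K^+$, let $\lambda = \delta/\max(\delta, w(z,u))$. Both $z_0$ and $z_0 + \lambda(z - z_0)$ lie in $C(u)$. The definition of $M^*(u)$ gives $\lambda |\ang{z - z_0, y}| \le \delta/4$, that is,
\begin{equation} \label{eq:tilt}
	|\ang{z - z_0, y}| ~\le~ \inv{4} \max(\delta, w(z,u)) \qquad \text{for all $z \in K^+$}.
\end{equation}
Let $z' \in K^+$ maximize $\ang{\cdot,v}$. Then
\[
	w(z,v) ~=~ \ang{z' - z, u + y}
		~=~ w(z,u) + \big( \ang{z' - z_0, y} - w(z',u) \big) - \ang{z - z_0, y}.
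\]
By Eq.~\eqref{eq:tilt} applied to $z'$, the expression in parentheses is at most $\delta/4$. By Eq.~\eqref{eq:tilt} applied to $z$, the last term contributes at most $\inv{4} \max(\delta, w(z,u))$. Adding these bounds proves (ii).

For (iii), recall that $w(x,u) \ge \delta$ and that $M^*(u)$ is symmetric about $u$. So (ii) gives $w(x, u \pm y) \le \frac{3}{2} w(x,u)$. By convexity of the slack in its second argument,
\[
	w(x,u+y) ~\ge~ 2 w(x,u) - w(x,u-y) ~\ge~ \inv{2} w(x,u). \qedhere
\]
\end{proof}

\subsection{Integrating over Caps}

For $r > 0$, define an operator $T_r$ that takes a function $f \in L^2(K^+)$ to the function on $\RE^d$ given by
\[
	(T_r f)(v) ~=~ \int_{\{z \in K^+ \,:\, w(z,v) \le r\}} f(z) \, dz.
\]
The next lemma bounds its norm, uniformly over all bodies. It is a variant of the classical $L^2$ estimate for the Radon transform (see, e.g., \cite{ObS82}). Convexity enters only through the fact that slacks are nonnegative. This leaves us free to choose a cutoff function on the negative axis so that its Fourier transform vanishes to high order at the origin.

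\begin{lemma} \label{lem:operator}
For all $r > 0$ and $f \in L^2(K^+)$, we have $\|T_r f\|_2 = O\big(r^{d/2}\big) \cdot \|f\|_2$.
\end{lemma}

\begin{proof}
Since $|T_r f| \le T_r |f|$, we may assume that $f \ge 0$. Extend $f$ by zero outside $K^+$. It is then integrable, and we let $\widehat{f}(\xi) = \int f(z) e^{-i \ang{z,\xi}} dz$.

Fix a smooth function $g \colon \RE \to \RE$ with $g(s) = 0$ for $s \le -1$ and $g(s) = (-1)^d e^{1-s}$ for $s \ge 0$. This is a Schwartz function, so $g(s) = \int \varphi(\tau) e^{i \tau s} d\tau$ for some Schwartz function $\varphi$. Let $\psi$ be the $d$th derivative of $g$. Then
\[
	\psi(s) ~=~ \int_{\RE} (i\tau)^d \varphi(\tau) e^{i \tau s} \, d\tau,
\]
and $\psi(s) = e^{1-s}$ for $s \ge 0$. In particular, $\psi \ge 1$ on $[0,1]$ and $\psi \ge 0$ on $[0,\infty)$. Because $w(z,v) \ge 0$ for all $z \in K^+$, it follows that
\[
	(T_r f)(v)
		~\le~ \int_{K^+} \psi\left(\frac{w(z,v)}{r}\right) f(z) \, dz
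		~=~ \int_{\RE} (i\tau)^d \varphi(\tau) \, e^{i \tau h_{K^+}(v)/r} \, \widehat{f}\left(\frac{\tau v}{r}\right) d\tau,
\]
where the equality holds by Fubini's theorem. The factor involving $h_{K^+}$ has modulus one. By Plancherel's theorem, for $\tau \ne 0$ the function $v \mapsto \widehat{f}(\tau v/r)$ has $L^2$ norm $(2\pi r/|\tau|)^{d/2} \|f\|_2$. Minkowski's integral inequality now yields
\[
	\|T_r f\|_2 ~\le~ (2\pi r)^{d/2} \, \|f\|_2 \int_{\RE} |\tau|^{d/2} |\varphi(\tau)| \, d\tau.
\]
The last integral is finite and depends only on $d$.
\end{proof}

\subsection{Counting Paths of Length Three}

We now have everything needed for Lemma~\ref{lem:incidence}. Let $\Lambda$ be the set of points of $K^+$ that are not in the interior of $K$. Every point $z$ of a cap $C(u)$ satisfies $\ang{z,u} \ge h_K(u)$, so all caps lie in $\Lambda$. Since $K \subseteq B$, Steiner's formula and the monotonicity of its coefficients under inclusion give
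\[
	\vol(\Lambda) ~\le~ \vol(B \oplus \delta) - \vol(B) ~=~ O(\delta).
\]
Let $r = 81\delta$, and define the set of \emph{paths}
\[
	\Pi ~=~ \big\{ (z',v,z,v') \in \Lambda \times \RE^d \times K^+ \times B ~:~ w(z',v) \le r, ~ w(z,v) \le r, ~ w(z,v') \le r \big\}.
\]
We estimate the $4d$-dimensional volume of $\Pi$ in two ways.

For the upper bound, let $T = T_r$, and let $T^*$ be its adjoint. Integrating over $z'$ gives $(T \one_{\Lambda})(v)$, and integrating over $v'$ and then $z$ gives $(T T^* \one_B)(v)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:operator},
\begin{equation} \label{eq:paths}
	\vol(\Pi)
		~=~ \int_{\RE^d} (T \one_{\Lambda})(v) \, (T T^* \one_B)(v) \, dv
		~\le~ \|T\|^3 \sqrt{\vol(\Lambda) \vol(B)}
		~=~ O\big(\delta^{(3d+1)/2}\big).
\end{equation}

For the lower bound, associate with each incident pair $(x,u) \in X_0 \times U_0$ the set
\[
	\Pi(x,u) ~=~ C(u) \times M^*(u) \times M(x) \times D(x).
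\]
By Lemma~\ref{lem:product}, its volume is at least $c_m^2 \delta^{2d}/8^d$, whatever the volumes of the four factors may be.

We claim that $\Pi(x,u) \subseteq \Pi$. Let $(z',v,z,v') \in \Pi(x,u)$. We have already seen that $z' \in \Lambda$, $z \in K^+$, and $v' \in B$. Lemma~\ref{lem:stable}(ii) gives $w(z',v) \le \frac{3}{2}\delta$. Lemma~\ref{lem:stable}(i) gives $w(z,v') \le \frac{3}{2} w(x,v') \le \frac{3}{2}\delta$. Finally, parts (i) and (iii) together give
\[
	w(z,v) ~\le~ \frac{3}{2} w(x,v) ~\le~ \frac{9}{4} w(x,u) ~\le~ 81\delta,
\]
which proves the claim.

Moreover, these sets are pairwise disjoint. If $M(x)$ and $M(x')$ share a point, then by Lemma~\ref{lem:stable}(i) the slacks of $x$ and $x'$ are within a factor of $3$ in every direction. Since $X_0$ is separated, the patches of its points are disjoint. By Lemma~\ref{lem:stable}(iii), the same holds for the patches of the vectors of $U_0$. Two distinct incident pairs differ in $x$ or in $u$, so their sets have disjoint third factors or disjoint second factors.

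By Eq.~\eqref{eq:paths}, the number of incident pairs is therefore at most
\[
	\frac{\vol(\Pi)}{c_m^2 \delta^{2d}/8^d}
		~=~ O\left(\delta^{\frac{3d+1}{2} - 2d}\right)
		~=~ O\left(1/\delta^{\frac{d-1}{2}}\right).
\]
This proves Lemma~\ref{lem:incidence}, and with it all of our theorems.

\section{Concluding Remarks}

We have shown that the exponent $d/4$ is not a barrier for approximate bichromatic closest pairs or for bottleneck spanning trees, and that it can be lowered to $d/8 + \eta$. The gain comes from letting each level of the search decide whether to copy the points or the queries. The Mahler volume, through the incidence bound, limits the product of the two costs.

The optimal exponent remains unknown. The incidence bound is tight, but our algorithm uses nothing about the graph of incidences beyond its number of edges, and it covers this graph by stars only. Any complete bipartite subgraph would serve equally well as a child. The worst case of our analysis is a dense graph, with about $2^{H/2}$ groups of degree about $2^{H/2}$. It would be interesting to know whether convexity forces such a graph to have an economical cover by large complete bipartite subgraphs.

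Two smaller questions also remain. The term $\eta$ comes from losing a constant factor at each level, and the hidden constants grow rapidly as $\eta$ decreases. Can the factor $1/\eps^{\eta}$ be replaced by a power of $\log\inv{\eps}$? Finally, our reductions use the fact that squared Euclidean distances become linear in one extra dimension. We do not know whether the same running times can be achieved for general norms.

\end{document}
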